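\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}

\begin{document}

\title[Global solutions of the fully nonlinear obstacle problem]{A classification result for global solutions of the fully nonlinear obstacle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The degeneration of free boundaries in the obstacle problem $F(D^2u)=\chi_{\{u>0\}}$ is modelled on global solutions. For nonlinear $F$, these had been classified only when the contact set is compact. We settle the unbounded case in all dimensions. First, for every convex uniformly elliptic $F$, the blowdown of the contact set is a linear subspace or half of one, and so is never a wedge. Second, if $F$ is also $C^1$, then apart from polynomials and half-space solutions there is exactly one global solution, up to translations and dilations, for each convex quadratic form $p$ with $F(D^2p)=1$ and each choice of either $\ker p$ or a half-space in $\ker p$. This is the nonlinear counterpart of the theorem of Eberle-Figalli-Weiss. The first result is an analogue of the theorem with which Choi-Haslhofer-Hershkovits excluded wing-like mean curvature flows.
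\end{abstract}

\maketitle

\section{Introduction}

The obstacle problem
\begin{equation}\label{eq_obstacle}
F(D^2u)=\chi_{\{u>0\}},\qquad u\geq 0,
\end{equation}
has a well developed regularity theory, going back to Caffarelli \cite{Caf} for the Laplacian and to Lee \cite{Lee} for nonlinear operators. Throughout this paper, $F$ is a convex, uniformly elliptic function of symmetric $n\times n$ matrices with $F(0)=0$, and $K=K_u=\{u=0\}$ is the \emph{contact set}. Blowups at a fixed free boundary point are half-space solutions or quadratic polynomials, and the singular points, where the latter occur, have been analyzed by Savin-Yu \cite{SY}. If the centers of the blowup are allowed to move, however, one has to expect arbitrary \emph{global solutions}, i.e. solutions on all of $\R^n$. These are the models for how the regular part of the free boundary degenerates near a singular point.\\

For the Laplacian, the classification of global solutions took about ninety years. Compact contact sets with interior are ellipsoids \cite{Dive,DF,FrS}. The unbounded case turned out to be much harder. It was solved by Sakai \cite{Sakai} in the plane, by Eberle-Shahgholian-Weiss \cite{ESW} under a dimension restriction, and in general by Eberle-Figalli-Weiss \cite{EFW}: a proper contact set with interior is a half-space, an ellipsoid, a paraboloid, or a cylinder over one of these. The proof in \cite{EFW} rests on Newtonian potentials, on the explicit paraboloid solutions, and on the Alt-Caffarelli-Friedman monotonicity formula.\\

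None of these tools is available for nonlinear $F$. Eberle-Yu \cite{EY} showed that for $n\geq 3$ the solutions with compact contact set are parametrized by their asymptotic polynomials, and recently Cao-Li \cite{CL} obtained a further description of the solutions with compact contact set by their behavior at infinity. To our knowledge, the unbounded case has remained open. Contact sets of global solutions are convex, but a priori they could be \emph{wing-like}, i.e. contain no line and yet be asymptotic to a cone of dimension at least two, such as a wedge.

\begin{question}[wing-like contact sets]\label{q1}
Can the contact set of a global solution of \eqref{eq_obstacle} be wing-like?
\end{question}

\begin{question}[unbounded contact sets]\label{q2}
What are the global solutions of \eqref{eq_obstacle} with unbounded contact set? In particular, do the paraboloid solutions have nonlinear analogues, and are these unique?
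\end{question}

\subsection{Main results}
Both questions concern the shape of $K$ at infinity.

\begin{definition}[blowdown]
The \emph{blowdown} of a nonempty contact set $K$ is the convex cone $\check K:=\lim_{\lambda\to0}\lambda K$. The \emph{blowdown} of $u$ is $\lim_{R\to\infty}R^{-2}u(R\,\cdot)$, if this limit exists.
\end{definition}

Our first theorem needs no differentiability of $F$, so it covers convex Bellman and Pucci operators.

\begin{theorem}[blowdown of contact sets]\label{thm_wing}
For every global solution with $K\neq\emptyset$, the cone $\check K$ is a linear subspace or a closed half-space of a linear subspace.
\end{theorem}

This answers Question \ref{q1}:

\begin{corollary}[no wing-like contact sets]
If $K\neq\emptyset$ contains no line, then $\check K$ is a point or a halfline.
\end{corollary}

Let $\cP$ be the compact set of convex quadratic forms $p$ with $F(D^2p)=1$, and write $\ker p=\{p=0\}$. We call a global solution \emph{trivial} if it is a polynomial or a half-space solution $\frac c2(x\cdot\nu-a)_+^2$. Translations and dilations form a group $G$, which acts on global solutions by
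\begin{equation}
(g\cdot u)(x)=\lambda^2u\big((x-a)/\lambda\big),\qquad g=(\lambda,a)\in(0,\infty)\times\R^n.
\end{equation}
Our main theorem answers Question \ref{q2}:

\begin{theorem}[classification of global solutions]\label{thm_main}
Assume in addition that $F\in C^1$.
\begin{enumerate}
\item[(i)] Every nontrivial global solution has a blowdown $p\in\cP$, and $\check K$ is either $\ker p$ or a closed half-space of $\ker p$.
\item[(ii)] Two nontrivial global solutions with the same $p$ and the same $\check K$ differ by a translation and a dilation.
\item[(iii)] For every $p\in \cP$ and every cone $Z$ that is either $\ker p$ or a closed half-space of $\ker p$, there is a nontrivial global solution with blowdown $p$ and $\check K=Z$.
\end{enumerate}
\end{theorem}

The solutions with $\check K=\ker p$ are cylinders over solutions with compact contact set. Their existence and uniqueness is the case studied in \cite{EY,CL}, and we include short proofs only to have it under our hypotheses. What is new is (i) for unbounded $K$, together with the existence and uniqueness of the remaining solutions, which take the place of the paraboloids. For the Laplacian, the argument gives another route to the result of \cite{EFW}. For nondifferentiable $F$ we prove only Theorem \ref{thm_wing}.

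\subsection{Outline and further results}
Question \ref{q1} is modelled on the work of Choi-Haslhofer-Hershkovits \cite{CHH} on ancient noncollapsed mean curvature flows in $\R^4$, see also \cite{DH}. They expand the flow around a cylinder. A dominant quadratic term confines the blowdown to the kernel of a quadratic form. Otherwise there is a nonvanishing linear term, whose coefficient vector is the same at all base points, and a wedge would require two different such vectors. Our fine expansion for \eqref{eq_obstacle} resembles theirs, with $p$ in the role of the cylinder, and we use it to prove uniqueness.\\

In Section \ref{sec_coarse}, we find the analogue of that vector: there are a single function $w\geq0$ and a linear functional $a$ such that $-\partial_eu=a(e)w$ for all $e\in\check K$. This gives Theorem \ref{thm_wing}. The tool is a boundary Harnack inequality outside of a possibly very thin convex set, proved by the iteration of De Silva-Savin \cite{DS}. The idea of using such an inequality to make derivatives proportional appears in \cite{CRS}.\\

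In Section \ref{sec_neutral}, we show that the quadratic term, which is the neutral mode of our problem, does not drift. This is an improvement of flatness at infinity, in the spirit of \cite{SY}. In Section \ref{sec_setup}, we prove a three-ball inequality of the type introduced by Simon \cite{Simon}, which assigns a degree to the lower order terms.\\

In Section \ref{sec_fine}, we show that $\check K$ spans $\ker p$. If $\check K$ is the nonnegative $x_n$-axis, we then prove that in suitable coordinates
\begin{equation}\label{eq_intro_fine}
u(Rx+\tau_R)=R^2p(x)+N(R)\big(\varphi_1(x)+o(1)\big)\quad\text{away from $\check K$},
\end{equation}
where $N(R)>0$. Here $\varphi_1=-x_n$ if $n\geq3$, and $\varphi_1$ is homogeneous of degree $3/2$ if $n=2$. We never need the exact size of $N(R)$, which for the Laplacian in $\R^3$ contains a logarithm.\\

In Section \ref{sec_unique}, we prove uniqueness. As in \cite{EFW}, we match the expansions of two solutions by an element of $G$. Since we have no monotonicity formula, we do this only approximately, at one very large scale. By \eqref{eq_intro_fine}, the $n+1$ parameters of $G$ generate all subquadratic solutions of the linearized problem, so the match improves at each smaller scale. Iterations of this kind were used for minimal hypersurfaces by Edelen-Spolaor \cite{ESp} and Edelen-Sz\'ekelyhidi \cite{ESz}. Finally, in Section \ref{sec_exist}, we construct the new solutions by blowing up long compact contact sets at their tips.

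\section{Coarse properties of global solutions}\label{sec_coarse}

In this section, $F$ is not assumed to be differentiable. Let $\cM^\pm_\Lambda$ be the Pucci operators with constants $\Lambda^{-1}$ and $\Lambda$, where $\Lambda$ is fixed so that $\cM_\Lambda^-(N)\leq F(M+N)-F(M)\leq \cM_\Lambda^+(N)$. We call a continuous function $f$ a \emph{subsolution} if $\cM^+_\Lambda(D^2f)\geq0$ in the viscosity sense, and write $f\in S(\Lambda)$ if both $f$ and $-f$ are subsolutions. From \cite{CC} we use the Harnack inequality and the H\"older estimate in $S(\Lambda)$, the Evans-Krylov estimate, and the local maximum principle: for nonnegative subsolutions and any $\eps>0$,
\begin{equation}\label{eq_lmp}
\sup_{B_r}f\leq C_\eps\Big(r^{-n}\int_{B_{2r}}f^\eps\Big)^{1/\eps}.
\end{equation}
If $q$ is a polynomial of degree two with $F(D^2q)=1$, then in $\{u>0\}$ every multiple of $u-q$ solves a homogeneous convex or concave equation with ellipticity $\Lambda$. Hence, the Evans-Krylov estimate bounds its $C^{2,\alpha}$-norm there in terms of its supremum.

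\subsection{Standard facts}
A solution of \eqref{eq_obstacle} is a continuous function $u\geq0$ with $F(D^2u)\leq1$ everywhere and $F(D^2u)=1$ in $\{u>0\}$, in the viscosity sense. We recall the following, see \cite{Lee,SY}.
\begin{itemize}
\item Solutions satisfy interior $C^{1,1}$-estimates and solve \eqref{eq_obstacle} almost everywhere. A global solution with $K\neq\emptyset$ satisfies $|D^2u|\leq C(n,\Lambda)$.
\item If $u(x)>0$, then $\sup_{B_r(x)}u\geq c(n,\Lambda)r^2$.
\item The Dirichlet problem in a ball with continuous nonnegative data is solvable, the comparison principle holds, and locally uniform limits of solutions are solutions.
\end{itemize}
By the second item, if $u_i\to u$ locally uniformly, then
\begin{equation}\label{eq_stab}
\text{every interior point of $K_u$ lies in $K_{u_i}$ for large $i$.}
\end{equation}
The next lemma is also well known \cite{Lee}.

\begin{lemma}[convexity]\label{lem_convex}
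Every global solution is convex. If $K$ has empty interior, then $u$ is a polynomial of degree two.
\end{lemma}

\begin{proof}
Suppose $K\neq\emptyset$ and $-m=\inf_{\{u>0\}}u_{ee}<0$. Center at a minimizing sequence and rescale so that the distance to $K$ is $1$. A subsequential limit $v$ satisfies $F(D^2v)=1$ and $v_{ee}\geq-m$ in $B_1\cup\{v>0\}$, and $v_{ee}(0)=-m$. As $F$ is convex, $-v_{ee}$ is a subsolution in this open set, so $v_{ee}\equiv-m$ in the component of $B_1$. On a suitable line, $v$ is thus a concave parabola until it reaches zero with nonzero slope. This is impossible for a nonnegative $C^1$-function, so $u$ is convex.

If $K$ has empty interior, it is therefore a null set, and $F(D^2u)=1$ in $\R^n$. By the Harnack inequality $u$ grows at most quadratically, so by the Evans-Krylov estimate it is a polynomial.
\end{proof}

\begin{lemma}[differences and derivatives]\label{lem_diff}
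Let $u,v$ be global solutions and let $f=u-v$ or $f=\partial_eu$. Then $f^+$, $f^-$ and $|f|$ are subsolutions in $\R^n$. Moreover, $\partial_eu\in S(\Lambda)$ in $\{u>0\}$.
\end{lemma}

\begin{proof}
In $\{u>v\}$ the function $u$ is $C^2$ and $F(D^2u)=1\geq F(D^2v)$, so $u-v$ is a subsolution there. Hence $(u-v)^+$ is a subsolution in $\R^n$, and likewise $(u-v)^-$. For $\partial_eu$, take $v$ to be a translate of $u$ and pass to the limit in the difference quotients.
\end{proof}

\subsection{The blowdown of the contact set}
Assume $0\in K$. Then $K/R$ decreases to $\check K$ as $R\to\infty$, so any compact set disjoint from $\check K$ is disjoint from $K/R$ for large $R$. Since $u$ is convex, we have
\begin{equation}\label{eq_monotone}
\check K=\{e\in\R^n:\partial_eu\leq0\text{ in }\R^n\}.
\end{equation}

\begin{proposition}[boundary Harnack inequality]\label{prop_bhp}
Suppose that $n\geq2$ and that $\check K$ is neither a hyperplane nor $\R^n$. If $f_1,f_2\geq0$ are directional derivatives of $u$ that do not vanish identically, then $f_1\geq cf_2$ in $\R^n$ for some $c>0$.
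\end{proposition}

\begin{proof}
Let $\rho=\operatorname{dist}(\cdot,K)$. By convexity, $\rho$ increases with unit speed along the ray $x+tD\rho(x)$, $x\notin K$, and each level set of $\rho$ has area at most $Cr^{n-1}$ in any ball of radius $r$. We start with a universal statement.

\begin{claim}[positivity]\label{claim_pos}
There are $a,\delta\in(0,1/2)$, depending only on $n$ and $\Lambda$, such that any directional derivative $f$ of $u$ with $f\geq-1$ in $B_{2R}$ and $f\geq a^{-1}$ in $B_{2R}\cap\{\rho\geq\delta R\}$ is nonnegative in $B_R$.
\end{claim}

\begin{proof}[Proof of the claim]
Fix $x_0\in B_R\setminus K$ and set $r_k=2^{-k}R$. We show by induction that
\begin{equation}\label{eq_ind}
f\geq-a^k\ \text{ in }B_{r_k}(x_0),\qquad f\geq a^{k-1}\ \text{ in }B_{r_k}(x_0)\cap\{\rho\geq\delta r_k\}.
\end{equation}
This holds for $k=0$. Assume it for $k$, and let $x\in B_{r_{k+1}}(x_0)$ with $\rho(x)\geq\delta r_{k+1}$. The point $x+\delta r_{k+1}D\rho(x)$ lies in $B_{r_k}(x_0)\cap\{\rho\geq\delta r_k\}$. The Harnack inequality for $f+a^k$ along the segment to this point gives $f(x)+a^k\geq c_0a^{k-1}$, where $c_0\in(0,1)$ is independent of $a$ and $\delta$. With $a=c_0/2$ we get $f(x)\geq a^k$. Next, in $B_{r_k}(x_0)$ the subsolution $f^-$ vanishes outside of $\{0<\rho<\delta r_k\}$, which has measure at most $C\delta r_k^n$ in this ball. By \eqref{eq_lmp}, in $B_{r_{k+1}}(x_0)$ we have $f^-\leq C\delta^{1/2}a^k\leq a^{k+1}$, if $\delta$ is small. This gives \eqref{eq_ind} for all $k$. Taking $\delta r_k\leq\rho(x_0)$ we obtain $f(x_0)>0$.
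\end{proof}

Fix $P\notin\check K$, and for large $R$ set $m_j=f_j(RP)$. Below, constants do not depend on $R$. Since $\R^n\setminus\check K$ is connected and $\check K\subseteq K$, the Harnack inequality shows that $f_j$ is comparable to $m_j$ on $\bar B_{5R}\cap\{\rho\geq\delta R\}$. Following the rays from above, we infer that $f_j\leq Cm_j(R/\rho)^\beta$ in $B_{4R}\setminus K$, for some $\beta>0$. In particular, $m_j>0$. By the coarea formula and \eqref{eq_lmp} with $\eps=1/(2\beta)$, it follows that $f_j\leq C_0m_j$ in $B_{2R}$.

Hence, for a large constant $A$, Claim \ref{claim_pos} (positivity) applies to $Af_1/m_1-f_2/(C_0m_2)$. Together with the same argument with the indices exchanged, this gives
\[
C^{-1}f_2/m_2\leq f_1/m_1\leq Cf_2/m_2\quad\text{in }B_R.
\]
Evaluating at a fixed point where $f_2>0$ shows that $m_1/m_2$ is bounded below. Letting $R\to\infty$ completes the proof.
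\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_wing}]
We can assume that $n\geq2$ and that $\check K$ is not a linear subspace. By \eqref{eq_monotone}, there is some $e_0\in\check K$ with $w:=-\partial_{e_0}u\not\equiv0$. Given $e\in\check K$, let $c\geq 0$ be maximal such that $-\partial_eu-cw\geq0$. The left hand side is again a directional derivative of $u$. By Proposition \ref{prop_bhp} (boundary Harnack inequality) and maximality, it vanishes identically. Hence, there is a linear functional $a$ on the span of $\check K$ with $-\partial_eu=a(e)w$, and $\check K=\{a\geq0\}$ by \eqref{eq_monotone}.
\end{proof}

\subsection{Reductions}\label{sec_red}
By \eqref{eq_monotone}, $u$ is invariant along $V=\check K\cap(-\check K)$. Its restriction to $V^\perp$ solves \eqref{eq_obstacle} for the operator $M\mapsto F(M\oplus0)$, which satisfies the same hypotheses as $F$. Conversely, solutions on $V^\perp$ extend to $\R^n$. In one dimension, the nontrivial solutions are $\frac c2(|x-a|-b)_+^2$, where $F(c)=1$ and $b>0$, and Theorem \ref{thm_main} is clear. So it suffices to study the following class.

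\begin{definition}[reduced solution]
A global solution is \emph{reduced} if it is nontrivial, $n\geq2$, $0\in K$, and $K$ contains no line.
\end{definition}

For a reduced solution, $K$ has nonempty interior and $\check K$ is a point or a halfline. We speak of the \emph{slit case} if $n=2$ and $\check K$ is a halfline, and of the \emph{thin case} otherwise. In the thin case, $\check K$ lies in a subspace of codimension two. In both cases, by \eqref{eq_stab} and Lemma \ref{lem_convex} (convexity), every subsequential limit of $R^{-2}u(R\,\cdot)$ as $R\to\infty$ belongs to $\cP$ and vanishes on $\check K$.

\section{Analysis of the neutral mode}\label{sec_neutral}

From now on we assume $F\in C^1$. The aim of this section is to show that the blowdown of $u$ exists. For a global solution with $0\in K$, we set
\begin{equation}
E(R)=\min_{q\in\cP}\,R^{-2}\sup_{B_R}|u-q|,\qquad \bar E(R)=\sup_{R'\geq R}E(R').
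\end{equation}
We say that $u$ is \emph{$\delta$-thin at scale $R$} if $\bar E(R)\leq\delta$ and $K\cap B_{R/\delta}$ lies in the $\delta R$-neighborhood of a linear subspace of codimension two.

\begin{proposition}[decay estimate]\label{prop_decay}
There are $\delta,\kappa\in(0,1)$ and $C<\infty$, depending only on $n$ and $F$, such that if $u$ is $\delta$-thin at all scales $R\geq1$, then there is some $p\in\cP$ with
\begin{equation}
\sup_{B_R}|u-p|\leq CR^{2-\kappa}\quad\text{for all }R\geq1.
\end{equation}
\end{proposition}

\begin{proof}
We claim that for suitable $L$ and $\delta$, being $\delta$-thin at scale $1$ implies $E(L)\leq\frac12\bar E(1)$. Fix $L\geq 2$, and suppose that this fails for solutions $u_i$ that are $\delta_i$-thin at scale $1$, where $\delta_i\to0$. Set $\eps_i=\bar E_{u_i}(1)>0$, and let $q_i$ attain $E_{u_i}(1)$. Passing to a subsequence, $q_i\to q$, and the subspaces converge to some $Y$. The minimizers at consecutive dyadic scales differ by at most $C\eps_i|x|^2$. Hence $f_i=(u_i-q_i)/\eps_i$ satisfies
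\[
\sup_{B_1}|f_i|\leq1,\qquad \sup_{B_R}|f_i|\leq CR^2(1+\log R)\quad\text{for }R\geq1.
\]
On compact sets disjoint from $Y$ we have $u_i>0$ for large $i$. By the Evans-Krylov estimate, a subsequence of $f_i$ converges in $C^2_{\rm loc}(\R^n\setminus Y)$ to a solution $\varphi$ of $\operatorname{tr}(DF(D^2q)D^2\varphi)=0$. Since $\varphi$ is locally bounded and $Y$ has codimension two, $\varphi$ extends to an entire solution. Thus $\varphi=Q+\ell$, where $Q$ is a quadratic form and $\ell$ is affine with $|\ell|\leq C(1+|x|)$.

Fix $x_0\notin Y$ and set $q_i'(x)=\frac12x\cdot D^2u_i(x_0)x$. Since $u_i$ is convex and positive at $x_0$, we have $q_i'\in\cP$. Moreover, $(q_i'-q_i)/\eps_i\to Q$. So the functions $(u_i-q_i')/\eps_i$ converge to $\ell$ in $L^2_{\rm loc}$, and their absolute values are subsolutions by Lemma \ref{lem_diff}. Now \eqref{eq_lmp} gives $E_{u_i}(L)\leq C\eps_i/L$ for large $i$, where $C$ is independent of $L$. This is a contradiction if $L>2C$.

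Applying the claim at all scales, we get $\bar E(LR)\leq\frac12\bar E(R)$ for $R\geq1$, hence $\bar E(R)\leq CR^{-\kappa}$. Summing the differences of the minimizers over dyadic scales yields the assertion.
\end{proof}

\begin{corollary}[existence of the blowdown]\label{cor_blowdown}
Every reduced solution has a blowdown $p\in\cP$, and $\check K\subseteq\ker p$. In the thin case, $u-p=O(|x|^{2-\kappa})$ as $|x|\to\infty$.
\end{corollary}

\begin{proof}
In the thin case, $u$ is $\delta$-thin at all large scales by Section \ref{sec_red}. In the slit case, only one element of $\cP$ vanishes on $\check K$.
\end{proof}

\section{Setting up the fine analysis}\label{sec_setup}

In Sections \ref{sec_setup} to \ref{sec_unique}, $u$ denotes a reduced solution with blowdown $p$. After a linear change of coordinates, which only affects $\Lambda$, we can assume that $DF(D^2p)$ is the identity and that
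\[
Z:=\check K\quad\text{is $\{0\}$ or the nonnegative $x_n$-axis.}
\]
We write $x=(x',x_n)$, and $D'$ for the gradient in $x'$.

Let $B$ be a ball centered at the origin. In the thin case, let $\cH(B)$ be the space of harmonic functions in $B$. In the slit case, let it be the space of continuous functions that vanish on $Z$ and are harmonic in $B\setminus Z$. Every $\varphi\in\cH(B)$ is a sum of homogeneous elements that are orthogonal on spheres, so
\begin{equation}\label{eq_parseval}
r^{-n}\int_{B_r}\varphi^2=\sum_{d\in\Sigma}a_d^2r^{2d}.
\end{equation}
In the thin case, the set of degrees is $\Sigma=\{0,1,2,\dots\}$. In the slit case, $\Sigma=\{\frac12,1,\frac32,\dots\}$, and with $\zeta=-x_2+ix_1$ the homogeneous elements are the multiples of $\operatorname{Re}\zeta^{k/2}$ for odd $k$ and of $\operatorname{Im}\zeta^{k/2}$ for even $k$. Set $\alpha=\min\Sigma$ and
\[
(\varphi_0,\varphi_1)=\begin{cases}(1,\,-x_n)&\text{in the thin case},\\ \big(\sqrt2\operatorname{Re}\zeta^{1/2},\,\tfrac{2\sqrt2}{3}\operatorname{Re}\zeta^{3/2}\big)&\text{in the slit case}.\end{cases}
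\]
These functions have degrees $\alpha$ and $1+\alpha$, and satisfy $-\partial_n\varphi_1=\varphi_0$ and $\varphi_0(e_1)=1$. The homogeneous elements of degree less than $2$ span the same space as
\begin{equation}\label{eq_modes}
\varphi_0,\ \varphi_1,\ x_1,\dots,x_{n-1},
\end{equation}
and only the multiples of $\varphi_0$ do not change sign.

\begin{definition}[admissible sequence]
A sequence $f_i\in C(B)$ is \emph{admissible} if:
\begin{enumerate}
\item[(a)] $f_i^+$ and $f_i^-$ are subsolutions in $B$;
\item[(b)] for each $\eta>0$ and each open $U\Subset B\setminus Z$, we have $f_i\in S(1+\eta)$ in $U$ for large $i$;
\item[(c)] in the slit case, $f_i^\pm$ vanishes on $(z_i^\pm+Z)\cap B$ for some points $z_i^\pm\to0$.
\end{enumerate}
\end{definition}

Suppose that $u_i,v_i$ are global solutions converging to $p$ in $B$, and that on each $U\Subset B\setminus Z$ they solve $F(D^2\cdot)=1$ for large $i$. Then their Hessians converge to $D^2p$ locally uniformly in $B\setminus Z$. Since $F\in C^1$, arbitrary multiples of $u_i-v_i$ satisfy (b). Taking limits of difference quotients, so do multiples of $\partial_eu_i$. Both satisfy (a) by Lemma \ref{lem_diff}. Concerning (c), note that $(u_i-v_i)^+$ and $\partial_eu_i$ vanish on $K_{u_i}$, and that $(u_i-v_i)^-$ vanishes on $K_{v_i}$.

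\begin{lemma}[compactness]\label{lem_compact}
A locally bounded admissible sequence has a subsequence that converges in $C^0_{\rm loc}(B\setminus Z)$ and in $L^2_{\rm loc}(B)$ to some $\varphi\in\cH(B)$. If $B_{2r}\Subset B$, then along this subsequence
\begin{equation}\label{eq_nonconc}
\limsup_{i\to\infty}\sup_{B_r}|f_i|\leq C\Big(r^{-n}\int_{B_{2r}}\varphi^2\Big)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
By (b) and the H\"older estimate, a subsequence converges to a harmonic function $\varphi$ in $B\setminus Z$. Dominated convergence gives convergence in $L^2_{\rm loc}$, and \eqref{eq_nonconc} follows from (a) and \eqref{eq_lmp}. In the thin case, $Z$ is removable for bounded harmonic functions. In the slit case, by (a), (c) and the standard barrier in a half ball, we have $f_i^\pm\leq C|x_1-z_i^\pm\cdot e_1|$ near any point of $Z\setminus\{0\}$. So $\varphi$ tends to zero there. In the variable $\zeta^{1/2}$, odd reflection produces a bounded harmonic function with an isolated, hence removable, singularity. Thus $\varphi\in\cH(B)$.
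\end{proof}

Let $\cF$ consist of the functions $\partial_eu$ and $u-p(\cdot-\tau)$, where $e,\tau\in\R^n$. For the former we put $\tau=0$. For $f\in\cF$ we write $M(R)=M_f(R)=\sup_{B_R}|f|$. By the above discussion, if $f_i\in\cF$ and $R_i/(1+|\tau_i|)\to\infty$, then arbitrary multiples of $f_i(R_i\,\cdot)$ form an admissible sequence.

\begin{proposition}[three-ball inequality]\label{prop_three}
For every $d\in(0,\infty)\setminus\Sigma$ there are $L>2$ and $R_0<\infty$ such that for all $f\in\cF$ and $R\geq R_0(1+|\tau|)$,
\begin{equation}\label{eq_three}
M(R)\geq L^dM(R/L)\quad\Longrightarrow\quad M(LR)\geq L^dM(R).
\end{equation}
\end{proposition}

\begin{proof}
If for a given $L$ there is no such $R_0$, we get an admissible sequence whose absolute values have supremum $1$ on $B_1$, at most $L^{-d}$ on $B_{1/L}$, and at most $L^d$ on $B_L$. Let $\varphi\in\cH(B_L)$ be a limit, and let $\eta=\operatorname{dist}(d,\Sigma)$. In \eqref{eq_parseval}, estimate the terms of degree less than $d$ using $B_{1/L}$ and the others using $B_L$. This gives $\int_{B_2}\varphi^2\leq C(d)L^{-2\eta}$, which contradicts \eqref{eq_nonconc} for large $L$.
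\end{proof}

\begin{corollary}[degree]\label{cor_degree}
Every nonzero $f\in\cF$ has a degree $\deg f\in\Sigma\cap[0,2]$ such that $M(R)=R^{\deg f+o(1)}$. As $R\to\infty$, the functions $f(R\,\cdot)/M(R)$ are locally bounded and subconverge, as in Lemma \ref{lem_compact}, to nonzero homogeneous elements of $\cH(\R^n)$ of degree $\deg f$. If $f$ does not change sign, then $\deg f=\alpha$.
\end{corollary}

\begin{proof}
The function $M$ is nondecreasing and $O(R^2)$, so $d_*=\limsup_{R\to\infty}\frac{\log M(R)}{\log R}$ lies in $[0,2]$. Let $d\notin\Sigma$. If $d>d_*$, then $M(LR)<L^dM(R)$ for all large $R$, since otherwise \eqref{eq_three} would give $d_*\geq d$. If $0<d<d_*$, then $M(LR)\geq L^dM(R)$ for some large $R=R_1$, and by \eqref{eq_three} for all $R=L^jR_1$. Consequently,
\[
M(sR)\leq C_ds^dM(R)
\]
holds for $s\geq1$ in the first case and for $s\leq1$ in the second case, provided $R$ and $sR$ are large. So $M(R)=R^{d_*+o(1)}$, and Lemma \ref{lem_compact} applies. The limits are nonzero by \eqref{eq_nonconc}, and by \eqref{eq_parseval} they contain only the degree $d_*$. The last statement holds since only multiples of $\varphi_0$ do not change sign.
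\end{proof}

\section{Fine analysis of the lower order modes}\label{sec_fine}

We first upgrade the inclusion $\check K\subseteq\ker p$. Together with Section \ref{sec_red} and Corollary \ref{cor_blowdown}, the next result proves Theorem \ref{thm_main}(i).

\begin{theorem}[kernel and blowdown]\label{thm_kernel}
The cone $\check K$ spans $\ker p$.
\end{theorem}

\begin{proof}
In the slit case this is clear. In the thin case, let $e\in\ker p$ be a unit vector. Since $K$ contains no line, $f=\partial_eu$ is nonzero. The function $u-p$ is convex along lines in direction $e$, so Corollary \ref{cor_blowdown} gives $M_f(R)\leq CR^{1-\kappa}$. Thus $\deg f=0$, and all limits in Corollary \ref{cor_degree} (degree) are nonzero constants. In particular, $f(Re_1)\neq0$ for large $R$, and after possibly replacing $e$ by $-e$ all these constants are negative.

It follows that the density of $\{f>0\}$ in $B_{2R}$ tends to zero. By \eqref{eq_lmp},
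\[
\sup_{B_R}f^+\leq\tfrac14\sup_{B_{2R}}f^+\quad\text{for all large }R.
\]
As $f$ grows at most linearly, this forces $f^+\equiv0$. So $e\in\check K$ by \eqref{eq_monotone}.
\end{proof}

Next, we remove the translations transverse to $\ker p$.

\begin{lemma}[centering]\label{lem_center}
In the thin case, there are $\tau_R\in(\ker p)^\perp$ with $|\tau_R|\leq R^{1/20}$ for large $R$, such that for $f_R=u-p(\cdot-\tau_R)$ the following holds. As $R\to\infty$, the functions $f_R(R\,\cdot)/M_{f_R}(R)$ are locally bounded and subconverge in $C^2_{\rm loc}(\R^n\setminus Z)$ to nonzero affine functions with gradient in $\ker p$.
\end{lemma}

\begin{proof}
Define $\tau_R$ by requiring that $Df_R(Re_1)=D(u-p)(Re_1)+Dp(\tau_R)$ lies in $\ker p$. By Corollary \ref{cor_blowdown} we have $\deg(u-p)\leq1$, so the bound for $\tau_R$ follows from the interior gradient estimate.

For fixed large $R$, the function $f_R$ also has degree at most $1$. By \eqref{eq_three} with $d=3/2$, it therefore satisfies $M(LR')<L^{3/2}M(R')$ for all $R'\geq R$. Hence Lemma \ref{lem_compact} (compactness) applies, and the limits are nonzero entire harmonic functions of subquadratic growth, i.e. affine functions. The convergence is in $C^2_{\rm loc}(\R^n\setminus Z)$ by the Evans-Krylov estimate, so their gradients lie in $\ker p$.
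\end{proof}

Suppose now that $Z$ is a halfline, so that $p$ is a positive definite form in $x'$. The function $w=-\partial_nu$ is nonnegative and nonzero. By Corollary \ref{cor_degree} (degree), we have $w(R\,\cdot)/w(Re_1)\to\varphi_0$ away from $Z$. Hence, the continuous function $N(R):=Rw(Re_1)$ is positive for large $R$, and
\begin{equation}\label{eq_N}
N(R)=R^{1+\alpha+o(1)},\qquad \lim_{R\to\infty}\frac{N(sR)}{N(R)}=s^{1+\alpha}\quad\text{for }s>0.
\end{equation}

\begin{theorem}[fine expansion]\label{thm_fine}
If $Z$ is a halfline, there are vectors $\tau_R=o(R)$ such that the functions
\begin{equation}
U_R(x)=\frac{u(Rx+\tau_R)-R^2p(x)}{N(R)}
\end{equation}
are locally bounded in $\R^n$ and converge to $\varphi_1$ in $C^2_{\rm loc}(\R^n\setminus Z)$ as $R\to\infty$.
\end{theorem}

\begin{proof}
Take $\tau_R=0$ in the slit case, and $\tau_R$ from Lemma \ref{lem_center} (centering) in the thin case. Set $f_R=u-p(\cdot-\tau_R)$ and $M=M_{f_R}$. Let $\varphi\neq0$ be a subsequential limit of $f_R(R\,\cdot)/M(R)$. The convergence is in $C^2_{\rm loc}(\R^n\setminus Z)$, and $\partial_nf_R=-w$. So along this subsequence $b=\lim N(R)/M(R)$ exists, and
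\begin{equation}\label{eq_b}
-\partial_n\varphi=b\varphi_0.
\end{equation}
It suffices to show that $\varphi$ is a multiple of $\varphi_1$, since then $\varphi=b\varphi_1$ and $b>0$.

In the slit case, \eqref{eq_N} and $b<\infty$ give $\deg(u-p)\geq3/2$. If the degree were $2$, then $b=0$ and $\varphi$ would be a nonzero multiple of $x_1x_2$, contradicting \eqref{eq_b}. So the degree is $3/2$, as required.

In the thin case, $\varphi=c-bx_n$, and we have to show that $c=0$. Let $L$ be the constant from Proposition \ref{prop_three} (three-ball inequality) for $d=1/2$. Fix $j\geq0$, set $R'=L^{-j}R$, and suppose that $M(R')<L^{1/2}M(R'/L)$ for some large $R$. By \eqref{eq_three}, this inequality propagates to the scales $R'/L,R'/L^2,\dots$, down to some $r\in[R^{1/10},LR^{1/10}]$. Since $M(r)\leq Cr^2$, we get $M(R')\leq CR^{7/10}$. On the other hand, $f_R$ is convex in $x_n$, so
\[
2M(R')\geq f_R\big(\tfrac{R'}2(e_1-e_n)\big)-f_R\big(\tfrac{R'}2e_1\big)\geq N(R'/2)=R^{1+o(1)}.
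\]
For large $R$ these bounds are incompatible. Hence, for each fixed $j$ we have $M(L^{-j}R)\leq L^{-j/2}M(R)$ for large $R$. In the limit this gives $|c|\leq L^{-j/2}$ for all $j$, so $c=0$.
\end{proof}

\section{Uniqueness}\label{sec_unique}

In this section, we prove Theorem \ref{thm_main}(ii). Let $v$ be a second reduced solution with the same $p$ and the same $Z$ as $u$.

\subsection{Unbounded contact sets}

\begin{theorem}[uniqueness in the unbounded case]\label{thm_unique}
If $Z$ is a halfline, then $u=g\cdot v$ for some $g\in G$.
\end{theorem}

\begin{proof}
With $N=N_u$, we measure the distance from $u$ to the orbit of $v$ by
\begin{equation}
D(R)=\frac1{N(R)}\inf_{g\in G}\sup_{B_R}|u-g\cdot v|.
\end{equation}

\begin{claim}[matching at large scales]\label{claim_match}
We have $D(R)\to0$ as $R\to\infty$.
\end{claim}

\begin{proof}[Proof of the claim]
Let $N_v$, $\sigma_s$ and $V_s$ be the analogues for $v$ of $N$, $\tau_R$ and $U_R$. By \eqref{eq_N} and continuity, for large $R$ there is some $s=s(R)\to\infty$ with $N_v(s)/s^2=N(R)/R^2$. Set $\lambda=R/s$ and $\tilde v(x)=\lambda^2v((x-\tau_R)/\lambda+\sigma_s)$. Then
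\[
(u-\tilde v)(Rx+\tau_R)/N(R)=U_R(x)-V_s(x).
\]
By Theorem \ref{thm_fine} (fine expansion) this tends to zero in $L^2_{\rm loc}$. By Lemma \ref{lem_diff} and \eqref{eq_lmp}, it tends to zero locally uniformly.
\end{proof}

\begin{claim}[improvement]\label{claim_improve}
There is some $\theta\in(0,1)$ such that $D(\theta R)\leq\frac12D(R)$ for all large $R$.
\end{claim}

\begin{proof}[Proof of the claim]
Fix $\theta<1/20$, and suppose that $D(\theta R_i)>\frac12D(R_i)$ for some $R_i\to\infty$. Then $D(R_i)>0$. Set $\eps_i=2D(R_i)$ and $\nu_i=N(R_i)/R_i^2$, both of which tend to zero. Let
\[
u_i(x)=R_i^{-2}u(R_ix+\tau_{R_i})=p(x)+\nu_iU_{R_i}(x).
\]
By definition of $D$, there are $v_i\in G\cdot v$ such that $h_i=(v_i-u_i)/(\eps_i\nu_i)$ satisfies $|h_i|\leq1$ in $B_{1/2}$.\\

\emph{Step 1: the sequence $h_i$ is admissible in $B_{1/2}$.} The functions $(v_i-p)/\nu_i$ are bounded and converge to $\varphi_1$ away from $Z$. Since $p>0$ off the $x_n$-axis and $\varphi_1>0$ on the negative $x_n$-axis, both $u_i$ and $v_i$ are eventually positive on each compact subset of $B_{1/2}\setminus Z$. This gives (b), and (a) always holds.

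In the slit case, $v_i$ must vanish at some points $z_i\to0$. Otherwise, the Evans-Krylov estimate for $(v_i-p)/\nu_i$ would show that $\varphi_1$ is $C^2$ near the origin, which is false. Thus $K_{v_i}\supseteq z_i+Z$. Since also $K_{u_i}\supseteq Z$, we get (c).

By Lemma \ref{lem_compact} (compactness), a subsequence of $h_i$ converges to some $h\in\cH(B_{1/2})$ with $|h|\leq1$. In view of \eqref{eq_parseval} and \eqref{eq_modes}, we can write
\begin{equation}\label{eq_h}
h=t\cdot D'p+c_0\varphi_0+c_1\varphi_1+\hat h,\qquad r^{-n}\int_{B_r}\hat h^2\leq Cr^4\quad\text{for }r\leq\tfrac12,
\end{equation}
where $t\in\R^{n-1}$ and $c_0,c_1\in\R$.\\

\emph{Step 2: the generators of $G$ do not concentrate.} We show that
\begin{equation}\label{eq_gen}
|\partial_nu_i|+|2u_i-x\cdot Du_i|\leq C\nu_i\quad\text{in }B_1.
\end{equation}
We know that $|u_i-p|\leq C\nu_i$ in $B_2$, which bounds $\partial_nu_i$ by convexity. As $2p=x\cdot Dp$, it remains to bound $x'\cdot D'(u_i-p)$. Let $C_1$ be a large constant. If $|x'|\geq C_1\sqrt{\nu_i}$, then $u_i>0$ in $B_{|x'|/2}(x)$, and the interior estimate gives $|D(u_i-p)(x)|\leq C\nu_i/|x'|$. If $|x'|\leq C_1\sqrt{\nu_i}$, then $u_i(x)+p(x)\leq C\nu_i$. Since both functions are nonnegative with bounded Hessian, this implies $|Du_i(x)|+|Dp(x)|\leq C\sqrt{\nu_i}$. In either case, \eqref{eq_gen} follows.\\

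\emph{Step 3: removing the low modes.} Set $a_i=\eps_i(\nu_it,-c_0)$ and $\mu_i=\eps_ic_1/(1-\alpha)$, and define $\gamma_i\in G$ by
\[
(\gamma_i\cdot u_i)(x)=(1+\mu_i)^2\,u_i\Big(\frac{x+a_i}{1+\mu_i}\Big).
\]
Writing $y=(x+sa_i)/(1+s\mu_i)$, we have
\[
(\gamma_i\cdot u_i-u_i)(x)=\int_0^1(1+s\mu_i)\Big[\mu_i\big(2u_i(y)-y\cdot Du_i(y)\big)+a_i\cdot Du_i(y)\Big]\,ds.
\]
By \eqref{eq_gen}, this is $O(\eps_i\nu_i)$ in $B_{1/2}$. By Theorem \ref{thm_fine} (fine expansion), locally uniformly away from $Z$ we have
\[
\frac{2u_i-y\cdot Du_i}{\nu_i}\to(1-\alpha)\varphi_1,\qquad\frac{\partial_nu_i}{\nu_i}\to-\varphi_0,\qquad D'u_i\to D'p.
\]
Hence $(\gamma_i\cdot u_i-u_i)/(\eps_i\nu_i)\to h-\hat h$, and so $(v_i-\gamma_i\cdot u_i)/(\eps_i\nu_i)\to\hat h$ in $L^2_{\rm loc}(B_{1/2})$. Now Lemma \ref{lem_diff}, \eqref{eq_lmp} and \eqref{eq_h} give
\[
\sup_{B_{3\theta}}|v_i-\gamma_i\cdot u_i|\leq C\theta^2\eps_i\nu_i
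\]
for large $i$, where $C$ depends only on $n$ and $\Lambda$. Since $\gamma_i$ tends to the identity, the same bound with $2C$ holds for $\gamma_i^{-1}\cdot v_i-u_i$ in $B_{2\theta}$. Scaling back and using $\tau_{R_i}=o(R_i)$ and \eqref{eq_N}, we obtain
\[
D(\theta R_i)\leq 2C\theta^2\eps_i\frac{N(R_i)}{N(\theta R_i)}\leq 8C\theta^{1-\alpha}D(R_i).
\]
As $\alpha\leq1/2$, this is a contradiction if $\theta$ is small.
\end{proof}

Combining the two claims, for large $R$ we get $D(R)\leq2^{-j}D(\theta^{-j}R)\to0$, so $D(R)=0$. Hence there are $g_j=(\lambda_j,a_j)\in G$ such that $g_j\cdot v\to u$ locally uniformly. It remains to show that $g_j$ subconverges in $G$.

The sets $K_u\cap\{x_n\leq T\}$ and $K_v\cap\{x_n\leq T\}$ are compact for every $T$, since they contain no halfline. Translating $v$, we can assume that $x_n$ attains its minimum over $K_v$ at the origin. Then it attains its minimum over $K_j=a_j+\lambda_jK_v$ at $a_j$. Fix an interior point $x_0$ of $K_u$, and set $T=x_0\cdot e_n$. By \eqref{eq_stab}, the convex sets $K_j\cap\{x_n\leq T\}$ contain $x_0$ for large $j$. Their limit points lie in the bounded set $K_u\cap\{x_n\leq T\}$, so by convexity they are eventually uniformly bounded. Thus $a_j\to a$ along a subsequence.

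If $\lambda_j\to0$, then $u=p(\cdot-a)$ would be trivial. If $\lambda_j\to\infty$, then $K_u$ would contain $a+\lambda K_v$ for all $\lambda>0$, and $Z$ would have interior points. So $g_j$ subconverges to some $g\in G$, and $u=g\cdot v$.
\end{proof}

\subsection{Compact contact sets}
In the remaining case, which is the one treated in \cite{EY,CL}, the comparison principle replaces the iteration.

\begin{proposition}[uniqueness in the compact case]
If $Z=\{0\}$, then $u=g\cdot v$ for some $g\in G$.
\end{proposition}

\begin{proof}
By Theorem \ref{thm_kernel}, $p$ is positive definite. By Lemma \ref{lem_center} (centering), $u-p(\cdot-\tau_R)$ has a strict sign on $\partial B_R$ for large $R$, and hence does not change sign in $B_R$. Since $K_u$ has interior points, we must have $u\leq p(\cdot-\tau_R)$ in $B_R$. In particular, $\tau_R$ lies in the compact set $K_u$. Letting $R\to\infty$ and translating, we can thus assume that $f:=p-u\geq0$, and likewise that $\tilde f:=p-v\geq0$. By Corollary \ref{cor_degree} (degree), $f(R\,\cdot)/f(Re_1)\to1$ away from the origin, and the same holds for $\tilde f$.

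Choose $s=s(R)\to\infty$ with $\tilde f(se_1)/s^2=f(Re_1)/R^2$, and set $\lambda_R=R/s$ and $v_\lambda=\lambda^2v(\cdot/\lambda)$. For fixed $\mu>0$ we have $p-v_{\mu\lambda_R}=(\mu^2+o(1))f$ on $\partial B_R$. Hence, given $\eta\in(0,1)$, for large $R$ the comparison principle yields
\[
v_{(1+\eta)\lambda_R}\leq u\leq v_{(1-\eta)\lambda_R}\quad\text{in }B_R.
\]
In particular, $(1-\eta)\lambda_RK_v\subseteq K_u\subseteq(1+\eta)\lambda_RK_v$, so $\lambda_R$ subconverges to some $\lambda\in(0,\infty)$. Letting $R\to\infty$ and then $\eta\to0$ gives $u=v_\lambda$.
\end{proof}

\section{Existence}\label{sec_exist}

We finish by proving Theorem \ref{thm_main}(iii). By Section \ref{sec_red}, we can assume that $n\geq2$ and that $Z$ is $\{0\}$ or the nonnegative $x_n$-axis.

\begin{proposition}[existence in the compact case, cf. \cite{EY,CL}]\label{prop_exist}
Every positive definite $p\in\cP$ is the blowdown of a nontrivial solution with compact contact set.
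\end{proposition}

\begin{proof}
For large $R$, solve \eqref{eq_obstacle} in $B_R$ with boundary values $p-1$. The solution lies between $p-1$ and $p$, so its contact set contains $0$ and is contained in $\{p\leq1\}$. This set is not $\{0\}$, since otherwise the solution would solve $F(D^2\cdot)=1$ in $B_R$ and be equal to $p-1$. After a dilation, we obtain solutions $u_j$ in balls $B_{R_j}$, where $R_j\to\infty$, with $0\leq u_j\leq p$, whose contact sets lie in $\bar B_1$ and meet $\partial B_1$.

The function $\psi=p-u_j\geq0$ belongs to $S(\Lambda)$ in $B_{R_j}\setminus\bar B_1$. For $2\leq r\leq R_j/2$, comparison with the convex function $\frac{|x|-1}{r-1}\min_{\partial B_r}\psi$ gives $\min_{\partial B_r}\psi\leq r\psi(2e_1)\leq Cr$. By the Harnack inequality, $\psi\leq C(1+|x|)$ in $B_{R_j/2}$. So a subsequential limit $u$ has blowdown $p$ and compact contact set. It vanishes at $0$ and at a point of $\partial B_1$, hence is nontrivial.
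\end{proof}

\begin{theorem}[existence in the unbounded case]
If $p\in\cP$ and $\ker p$ is the $x_n$-axis, then there is a nontrivial solution with blowdown $p$ for which $\check K$ is the nonnegative $x_n$-axis.
\end{theorem}

\begin{proof}
Choose positive definite $p_j\in\cP$ with $p_j\to p$, e.g. suitable multiples of $p+|x|^2/j$. Let $u_j$ be the corresponding solutions from Proposition \ref{prop_exist}, translated so that
\begin{equation}\label{eq_tip}
0\in K_{u_j}\subseteq\{x_n\geq0\}.
\end{equation}
Fix a small $\eta>0$, with $\eta<\sup_{B_1}p$, and let
\[
r_j=\inf\big\{r>0:\ \textstyle\sup_{B_R}|u_j-p|\leq\eta R^2\text{ for all }R\geq r\big\}.
\]
This is finite for large $j$. It is also positive. Indeed, any blowup of $u_j$ at $0$ vanishes on a cone with interior points, hence on a half-space through $0$ by Theorem \ref{thm_wing}. Since $p$ is even, such a function is not $\eta$-close to $p$ in $B_1$.

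After a dilation we have $r_j=1$. A subsequence of $u_j$ converges to a global solution $u$ with $u(0)=0$ and
\begin{equation}\label{eq_norm}
\sup_{B_1}|u-p|=\eta,\qquad\sup_{B_R}|u-p|\leq\eta R^2\quad\text{for }R\geq1.
\end{equation}
In particular, $u$ is neither zero nor a half-space solution. So it has a blowdown in $\cP$, by Theorem \ref{thm_main}(i) or because it is a polynomial.

\begin{claim}[no loss of the blowdown]
The blowdown of $u$ is $p$.
\end{claim}

\begin{proof}[Proof of the claim]
Suppose first that $n\geq3$. For $R\geq1$ we have $p\leq\eta R^2/\delta^2$ on $K_{u_j}\cap B_{R/\delta}$. So if $\eta$ was chosen small enough, then $u_j$ is $\delta$-thin at all scales $R\geq1$. Proposition \ref{prop_decay} (decay estimate) gives $\sup_{B_R}|u_j-p_j|\leq CR^{2-\kappa}$, and we can let $j\to\infty$.

Now let $n=2$. Choose $y_j\in K_{u_j}$ of maximal norm, and set $\hat u_j=|y_j|^{-2}u_j(|y_j|\,\cdot)$. The contact sets of the $\hat u_j$ lie in $\bar B_1$. By \eqref{eq_stab} and Lemma \ref{lem_convex}, for any $R_k\to\infty$ and any indices $j_k$, the limits of $R_k^{-2}\hat u_{j_k}(R_k\,\cdot)$ belong to $\cP$. Thus, all $\hat u_j$ are $\delta$-thin at all scales above some fixed $R_1$, and therefore
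\begin{equation}\label{eq_hat}
\sup_{B_R}|\hat u_j-p_j|\leq CR^{2-\kappa}\quad\text{for }R\geq R_1.
\end{equation}
So any subsequential limit $\hat u$ has blowdown $p$. If $K_{\hat u}$ had interior points, it would lie in $\bar B_1$ by \eqref{eq_stab}, contradicting Theorem \ref{thm_kernel} (kernel and blowdown). Hence $\hat u=p$.

Together with \eqref{eq_hat}, this shows that $r_j/|y_j|\to0$, i.e. $|y_j|\to\infty$. Together with \eqref{eq_tip}, it shows that $y_j/|y_j|\to e_2$. Since $u_j$ vanishes on the segment from $0$ to $y_j$, the limit $u$ vanishes on the nonnegative $x_2$-axis. The only element of $\cP$ that vanishes there is $p$.
\end{proof}

If $u$ were a polynomial, it would be equal to its blowdown $p$, contradicting \eqref{eq_norm}. So $u$ is nontrivial, and $K$ has interior points. By \eqref{eq_stab} and \eqref{eq_tip}, we have $K\subseteq\{x_n\geq0\}$. Theorem \ref{thm_main}(i) now shows that $\check K$ is the nonnegative $x_n$-axis. With this, the proof of Theorem \ref{thm_main} is complete.
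\end{proof}

\end{document}
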